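\documentclass[a4paper,11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[ruled,vlined,linesnumbered]{algorithm2e}
\usepackage{hyperref}

\DontPrintSemicolon
\SetKwInput{KwInput}{Input}
\SetKwInput{KwOutput}{Output}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{open}{Open Problem}

\newcommand{\bigo}{\mathcal{O}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\defn}[1]{\textbf{\emph{#1}}}

\title{Online Min-Plus Products Are No Harder\\ than Online Linear Algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In Online Matrix-Vector multiplication (OMv), an $n\times n$ matrix has to be
multiplied with $n$ vectors, and each product is due before the next vector
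arrives. The min-plus version of this problem is the online counterpart of
All-Pairs Shortest Paths. So far it was known to reduce to unweighted versions
of OMv only for small or structured weights.

We remove this restriction. If OMv over the integers, or over any fixed finite
field, can be solved in time $\bigo(n^{3-\eps})$, then Min-Plus OMv with
arbitrary polynomially bounded integer weights can be solved in time
$\bigo(n^{3-\delta})$ for some $\delta>0$. Over the integers the reduction is
deterministic, and it extends to an equivalence between OMv and several weighted
counting and selection problems.

The proof rests on an elementary fact about addition. Outside a sparse set of
exceptions, the indicator function of $x+y+z=0$ is a sum of few product
functions, and each exception is caused by only two of the three summands. The
product functions can be handled by linear algebra, and the exceptions can be
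listed online and corrected one by one.
\end{abstract}

\section{Introduction}

Given a matrix $M$ and a vector $v$ with entries in $\Z\cup\{\infty\}$, their
min-plus product is the vector with entries $(M\star v)_i=\min_j(M_{ij}+v_j)$.
In the Min-Plus OMv problem we receive an $n\times n$ matrix $M$, followed by
$n$ vectors $v$, and we have to report each product $M\star v$ before we see the
next vector. One such product is one round of the Bellman--Ford algorithm, or
one step of the Viterbi algorithm. The obvious solution takes time $\bigo(n^3)$
in total. No \emph{truly subcubic} algorithm, i.e., one running in time
$\bigo(n^{3-\eps})$ for a constant $\eps>0$, is known.

The same holds for the Boolean version of the problem, where Larsen and
Williams~\cite{LW17} save a factor of $2^{\Omega(\sqrt{\log n})}$. The OMv
Hypothesis~\cite{HKNS15} rules out polynomial savings for Boolean OMv, and it is
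the source of many lower bounds for dynamic problems (see~\cite{AASW26} for a
recent use). Boolean OMv can be made harder in two ways. We can introduce
\emph{weights}, which gives Min-Plus OMv, or we can introduce \emph{counting},
which gives the ordinary matrix-vector product over the integers or over a
finite field. Each of the two comes with its own hardness assumption.

Suppose that a truly subcubic algorithm for the ordinary product is found, as it
was for the offline problem in 1969~\cite{Str69}.

\begin{center}\itshape
Would the min-plus product have to follow,\\
or can weights be a separate source of hardness for online problems?
\end{center}

We show that it would have to follow.

\subparagraph{Which weights could be handled before?}
If all weights lie in $\{0,\dots,W\}$, one can spend an ordinary product on each
pair of values. This and similar encodings~\cite{AGM97} lose a factor polynomial
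in $W$, so they help only if $W$ is a small power of $n$. Hu and
Polak~\cite{HP25} show that several non-Boolean versions of OMv are equivalent
to the Boolean one, among them the equality, dominance, min-max, and bounded
monotone min-plus products. General weights are not covered by their results.

\subparagraph{What is known offline?}
When all vectors are given at once, Min-Plus OMv becomes the min-plus matrix
product, which is equivalent to All-Pairs Shortest Paths. Alman and
Vassilevska Williams~\cite{AV26} recently gave a truly subcubic algorithm for
it; see also~\cite{CIMY26}. Their main tool computes selected entries of a
product of two thin matrices, and its savings come from combining many columns
of the second matrix. These columns are not available in the online setting, and
they list OMv among the problems that their work does not affect. We need an
argument that handles one vector at a time, and that uses the algorithm for the
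ordinary product only as a black box.

\subsection{Our contribution}

We start with the problems that we reduce to. In \defn{Counting OMv} we are given
$A\in\{0,1\}^{n\times n}$, and then $n$ vectors $w\in\{0,1\}^n$ arrive online.
For each of them we have to output $Aw$ over the integers. In
\defn{Mod-$q$ OMv}, for a fixed integer $q\ge2$, we only have to output
$Aw\bmod q$. The latter is a special case of OMv over any field of
characteristic $q$. Running times always include preprocessing and all $n$
rounds.

\begin{theorem}\label{thm:main}
Fix $\eps\in(0,1]$ and integers $c\ge1$ and $q\ge2$. There is
$\delta=2^{-\bigo(c/\eps)}>0$ such that the following holds for Min-Plus OMv
with entries in $\{-n^c,\dots,n^c\}\cup\{\infty\}$.
\begin{enumerate}
\item If Counting OMv can be solved in time $\bigo(n^{3-\eps})$, then Min-Plus
OMv can be solved in time $\bigo(n^{3-\delta})$. The reduction is deterministic.
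\item If Mod-$q$ OMv can be solved in time $\bigo(n^{3-\eps})$, then Min-Plus
OMv can be solved in time $\bigo(n^{3-\delta})$, with high probability.
\end{enumerate}
\end{theorem}

Thus Min-Plus OMv lies between Boolean OMv and OMv over $\mathbb F_2$. Every
lower bound that is proved by a reduction from Counting OMv or Mod-$q$ OMv
already holds if we only assume that Min-Plus OMv is hard. We stress that
Theorem~\ref{thm:main} is an implication. We do not obtain a truly subcubic
algorithm for any of these problems, and we do not reduce Min-Plus OMv to
Boolean OMv (see Section~\ref{sec:open}).

\subparagraph*{An equivalence class.}
Our reduction counts the solutions of an equation, which is more than
Theorem~\ref{thm:main} needs. The central problem is the following online
version of Exact Triangle.

\begin{problem}[Exact OMv]
Preprocess $M\in\{0,\dots,n^c\}^{n\times n}$. In each of $n$ rounds, receive
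$u,v\in\{0,\dots,n^c\}^n$ and $w\in\{0,1\}^n$, and output for every row $i$ the
number
\[ \sum_{j} w_j\cdot[M_{ij}+v_j=u_i]. \]
\end{problem}

\begin{theorem}\label{thm:exact}
Fix $\eps\in(0,1]$ and integers $c\ge1$ and $q\ge2$. If Counting OMv can be
solved in time $\bigo(n^{3-\eps})$, then Exact OMv can be solved in time
$\bigo(n^{3-\delta})$, where $\delta=2^{-\bigo(c/\eps)}$. If Mod-$q$ OMv can be
solved in time $\bigo(n^{3-\eps})$, then the answers to Exact OMv can be
computed modulo $q$ in time $\bigo(n^{3-\delta})$. Both reductions are
deterministic.
\end{theorem}

For problems that count, we also get the converse. So weights do not matter for
the existence of a truly subcubic algorithm.

\begin{theorem}\label{thm:equiv}
Fix an integer $c\ge1$. In the problems below, the matrix $M$ is given in
advance, the vectors arrive online, and all entries are in $\{0,\dots,n^c\}$.
Either all of the problems have truly subcubic algorithms or none of them does.
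\begin{enumerate}
\item Counting OMv.
\item Exact OMv.
\item Given $u$ and $v$, count for each $i$ the indices $j$ with
$M_{ij}+v_j<u_i$.
\item Given $v$ and ranks $\rho_1,\dots,\rho_n$, report for each $i$ the
$\rho_i$-th smallest of the sums $M_{ij}+v_j$.
\item Given $v$, report $M\star v$ and, for each $i$, the number of indices $j$
that attain the minimum.
\end{enumerate}
\end{theorem}

\subparagraph*{Algorithm outline.}
After splitting the weights into a constant number of blocks, Exact OMv asks us
to count solutions of $x_i+y_{ij}+z_j=0$ in a group $\Z_p^k$. Here $y$ is fixed,
while $x$ and $z$ arrive online. Call a set $X\times Y\times Z$ a \defn{box}.
For a single box, counting the indices $j$ with
$(x_i,y_{ij},z_j)\in X\times Y\times Z$ is an ordinary matrix-vector product,
and its matrix depends only on $y$ and $Y$. However, the solutions of
$x+y+z=0$ cannot be written as a sum of fewer boxes than there are group
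elements, and we can afford only a small power of that number.

We therefore allow mistakes. Write residues as vectors of digits in a large
constant base. The squared length of the sum of three vectors consists of three
terms that depend on one summand each, and of three inner products. For most
triples the inner products are small. Then the first three terms tell us that
the sum is one of only a few short vectors, and a small hash value tells us
which one. Both tests are described by few boxes. They can fail only if some
\emph{two} summands have a large inner product, in which case we call these two
\emph{aligned}.

The algorithm has three stages (see Algorithm~\ref{alg:main}). In the first
stage we shift the instance so that aligned pairs are rare, and we list the
matrix entries that contain one. This takes subquadratic time because alignment
involves only two summands, so that buckets prepared in advance suffice. In the
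second stage we count all triples in all boxes, using the assumed algorithm. In
the third stage we visit the listed entries and replace their contribution with
the correct one.

\begin{algorithm}[t]
\caption{Counting zero sums in $\Z_p^k$ for a preprocessed matrix $y$}
\label{alg:main}
\KwInput{Vectors $x,z\in(\Z_p^k)^n$ and $w\in\{0,1\}^n$}
\KwOutput{The numbers $\sum_j w_j[x_i+y_{ij}+z_j=0]$ for all $i$}
Find a shift $(r,s)$ with few exceptional entries, and their list $E$
  \tcp*{Stage 1}
Let $\hat x,\hat y,\hat z$ denote the instance shifted by $(r,s)$\;
$S_i\gets\sum_j w_j\,N_k(\hat x_i,\hat y_{ij},\hat z_j)$ for all $i$
  \tcp*{Stage 2}
\ForEach(\tcp*[f]{Stage 3}){$(i,j)\in E$}{
  $S_i\gets S_i+w_j\big([x_i+y_{ij}+z_j=0]-N_k(\hat x_i,\hat y_{ij},\hat z_j)\big)$\;
}
\Return{$S$}
\end{algorithm}

\subparagraph*{Related techniques.}
Controlling a linear equation through squared lengths of digit vectors goes back
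to Behrend~\cite{Beh46}. Closest to our boxes is the construction by Alon,
Moitra, and Sudakov~\cite{AMS12} of nearly complete graphs that decompose into
large induced matchings. It also discards the few pairs of vectors at an
atypical distance. Alman and Williams~\cite{AW17} use the concentration of inner
products to write a matrix as a low-rank matrix plus a sparse one. Counting
algebraically and then subtracting explicitly listed false positives is a known
strategy for structured min-plus products, see, e.g.,~\cite{CDXZ22}. The
bit-by-bit reductions in Section~\ref{sec:minima} are online versions of
standard ones~\cite{VW13,VW18}. None of these results is used as a black box.

\subsection{Open problems}\label{sec:open}

Our reduction subtracts counts, and so it needs more than a Boolean product.

\begin{open}
Does a truly subcubic algorithm for Boolean OMv give one for Min-Plus OMv?
\end{open}

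By Theorem~\ref{thm:main}, a positive answer would follow from a reduction of
Mod-$q$ OMv to Boolean OMv. Such a reduction may be hard to find, since Boolean
OMv has a fast cell-probe data structure~\cite{CKL18} whose idea does not seem
to apply modulo~$q$.

We also rely on the digits of the weights. Offline, real weights reduce to
integer weights~\cite{FPS26}.

\begin{open}
Does Theorem~\ref{thm:main} hold for real weights that can only be added,
subtracted, and compared?
\end{open}

\subsection{Notation and preliminaries}

We work in the word RAM model with $\Theta(\log n)$-bit words. We write $[P]$
for the number that is $1$ if the statement $P$ holds and $0$ otherwise.
Asymptotic notation hides factors that depend on $\eps$, $c$, and $q$, except in
the bound $2^{-\bigo(c/\eps)}$, where the constant is absolute. We assume that
$n$ is large enough in terms of these parameters.

We call the assumed algorithm for Counting OMv or Mod-$q$ OMv the \defn{oracle}.
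An online algorithm for $n$ vectors can serve $tn$ vectors at $t$ times the cost,
by restarting it after every $n$ vectors. The oracle may be a Monte Carlo
algorithm. In that case we take the majority answer of $\bigo(\log n)$
independent copies. Correct answers are unique, so until the first error the
inputs of a copy do not depend on its random bits, and a union bound applies.

\subparagraph*{Parameters.}
Throughout Sections~\ref{sec:shift}--\ref{sec:correct} we let
\[
k=\lceil 10c/\eps\rceil,\qquad B=2^{11k}+1,\qquad
m=\big\lfloor\log_B n^{\eps/8}\big\rfloor,\qquad p=B^m .
\]
So $k$ and $B$ are constants, $B$ is odd, and $n^{\eps/8}/B<p\le n^{\eps/8}$. We
further set
\[ \delta=\frac{\eps}{B^4\ln B}=2^{-\bigo(c/\eps)} . \]

\subparagraph*{Digits and alignment.}
Every $a\in\Z_p$ has a unique vector of \defn{balanced digits}
\[
\vec a\in\Big\{-\tfrac{B-1}{2},\dots,\tfrac{B-1}{2}\Big\}^m
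\quad\text{with}\quad \sum_{t=0}^{m-1}\vec a_tB^t\equiv a\pmod p .
\]
Two residues $a,a'\in\Z_p$ are \defn{aligned} if $|\ip{\vec a}{\vec a'}|>m$. We
tabulate this relation in time $\bigo(p^2m)$. For $x\in\Z_p^k$ we write
$x^0,\dots,x^{k-1}\in\Z_p$ for its coordinates, and we call them \defn{blocks}.

\subsection{Organization}
Sections~\ref{sec:shift}, \ref{sec:boxes}, and~\ref{sec:correct} describe the
three stages and prove Theorem~\ref{thm:exact}. Section~\ref{sec:minima} derives
Theorems~\ref{thm:main} and~\ref{thm:equiv}. Section~\ref{sec:large} deals with
weights of arbitrary size, and Section~\ref{sec:arrivals} gives an application
to shortest paths in a growing graph.

\section{Stage 1: Choosing a shift}\label{sec:shift}

In this section and the next one, $y\in(\Z_p^k)^{n\times n}$ is a matrix given in
advance, and $x,z\in(\Z_p^k)^n$ are the vectors of the current query. A
\defn{shift} is a pair $(r,s)\in\Z_p^2$. It turns the instance into
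\[
\hat x_i^b=x_i^b+r,\qquad \hat y_{ij}^b=y_{ij}^b-r-s,\qquad \hat z_j^b=z_j^b+s .
\]
The same shift is applied to all rows, columns, and blocks. It does not change
any sum $x_i+y_{ij}+z_j$. We call an entry $(i,j)$ \defn{exceptional} for this
shift if, for some block $b$, two of the three residues
$\hat x_i^b,\hat y_{ij}^b,\hat z_j^b$ are aligned.

\begin{lemma}\label{lem:shift}
After preprocessing $y$ in time $\bigo(n^2)$, one can, given $x$ and $z$,
deterministically find a shift with $\bigo(n^{2-\delta})$ exceptional entries
and list each of these entries once. This takes time $\bigo(n^{2-\delta})$.
\end{lemma}

\begin{proof}
An \emph{incidence} of a shift consists of an entry $(i,j)$, a block $b$, and a
choice of two of $\hat x_i^b,\hat y_{ij}^b,\hat z_j^b$ that are aligned. An entry
is exceptional if and only if it has an incidence. The algorithm counts the
incidences of every shift, and lists those of the best one.

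During preprocessing we store, for each row $i$, block $b$, and $a\in\Z_p$, the
list of columns $j$ with $y_{ij}^b=a$, together with its length. We do the same
with rows and columns exchanged. A query works as follows.
\begin{itemize}
\item For each block $b$, compute the $p\times p$ table that counts the entries
$(i,j)$ by the value of $(x_i^b,y_{ij}^b)$. To do so, add up the stored lengths
of all rows with the same $x_i^b$. Compute the table for $(z_j^b,y_{ij}^b)$ in
the same way from the columns. Obtain the table for $(x_i^b,z_j^b)$ by bucketing
the rows by $x_i^b$ and the columns by $z_j^b$.
\item For each shift, read its number of incidences off these tables. Pick a
shift with the fewest incidences.
\item For each row $i$, block $b$, and $a\in\Z_p$ such that $x_i^b+r$ and
$a-r-s$ are aligned, go through the stored list of columns with $y_{ij}^b=a$.
This lists all incidences between $\hat x$ and $\hat y$. List the other two
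kinds in the same way, using the column lists and the buckets.
\item Report an entry only at its first incidence, in a fixed order of the $3k$
possible ones. This can be checked in constant time.
\end{itemize}

\subparagraph*{Number of incidences.}
Let $a,a'\in\Z_p$ be independent and uniform. Then the products
$\vec a_t\vec a'_t$ are independent, have mean zero, and lie in
$[-B^2/4,B^2/4]$. By Hoeffding's inequality~\cite{Hoe63}, $a$ and $a'$ are
aligned with probability at most
\[
\lambda=2\exp\Big(-\frac{2m^2}{m(B^2/2)^2}\Big)=2\exp(-8m/B^4).
\]
Since $m\ge\eps\ln n/(8\ln B)-1$, we have $\lambda=\bigo(n^{-\delta})$.

Now let $(r,s)$ be a uniformly random shift. Each of the maps that send $(r,s)$
to $(r,s)$, to $(r,-r-s)$, and to $(s,-r-s)$ is a bijection of $\Z_p^2$. So any
two of $\hat x_i^b,\hat y_{ij}^b,\hat z_j^b$ are independent and uniform. The
expected number of incidences is therefore at most $3k\lambda n^2$, and the best
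shift has $\bigo(n^{2-\delta})$ of them.

\subparagraph*{Running time.}
Preprocessing takes time $\bigo(n^2+np)$. The tables take time $\bigo(np+p^2)$,
and evaluating all shifts takes time $\bigo(p^4)$. Listing takes time $\bigo(np)$
plus the number of incidences. As $p\le n^{1/8}$, the last term dominates the
bound on the query time.
\end{proof}

\section{Stage 2: Counting boxes}\label{sec:boxes}

We first construct the boxes for a single block. The lemma below says nothing
about triples with an aligned pair. They may lie in any number of boxes.

\begin{lemma}\label{lem:boxes}
There is a list $\mathcal B$ of at most $2^{11m}$ boxes
$X\times Y\times Z\subseteq\Z_p^3$ with the following property. Let $N(x,y,z)$
be the number of boxes in $\mathcal B$ that contain $(x,y,z)$. If no two of
$x,y,z\in\Z_p$ are aligned, then
\[ N(x,y,z)=[x+y+z=0]. \]
Membership tables for all sides of the boxes, and a table of $N$, can be computed
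deterministically in time $p^4m^{\bigo(1)}$.
\end{lemma}

\begin{proof}
We need three ingredients: the possible carries, a hash function for short
vectors, and the expansion of a squared length.

\subparagraph*{Carries.}
Let $\mathcal T$ be the set of vectors $\tau\in\Z^m$ of the form
$\tau_t=B\gamma_{t+1}-\gamma_t$, where $\gamma_0=0$ and
$\gamma_1,\dots,\gamma_m\in\{-1,0,1\}$. We have $|\mathcal T|\le3^m$. We claim
that
\begin{equation}\label{eq:carry}
x+y+z=0\text{ in }\Z_p\quad\Longleftrightarrow\quad
\vec x+\vec y+\vec z\in\mathcal T .
\end{equation}
If $\tau\in\mathcal T$, then $\sum_t\tau_tB^t=\gamma_mB^m\equiv0\pmod p$, which
gives one direction. For the other one, let $\sigma=\vec x+\vec y+\vec z$ and
put $\gamma_t=B^{-t}\sum_{t'<t}\sigma_{t'}B^{t'}$ for $0\le t\le m$. These are
integers, because $B^m$ divides $\sum_{t'<m}\sigma_{t'}B^{t'}$. From
$|\sigma_{t'}|\le3(B-1)/2$ we get $|\gamma_t|<3/2$. Finally,
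$\sigma_t=B\gamma_{t+1}-\gamma_t$.

\subparagraph*{Short vectors.}
Let $\mathcal S=\{d\in\Z^m:\|d\|^2\le12m\}$. Then
\[
|\mathcal S|\le\sum_{d\in\Z^m}e^{m-\|d\|^2/12}
=\Big(e\sum_{a\in\Z}e^{-a^2/12}\Big)^m
\le\big(e(1+\sqrt{12\pi})\big)^m<20^m .
\]
Pick a prime $Q$ with $20^m<Q\le2\cdot20^m$. We choose
$h_0,\dots,h_{m-1}\in\Z_Q$ such that the linear map
$h(d)=\sum_t h_td_t\bmod Q$ satisfies
\begin{equation}\label{eq:hash}
h(d)\ne0\quad\text{for all }d\in\mathcal S\setminus\{0\}.
\end{equation}
Suppose that $h_0,\dots,h_{t-1}$ are already chosen. Consider $d\in\mathcal S$
whose last nonzero coordinate is $d_t$. As $0<|d_t|<Q$, this vector rules out
exactly one value of $h_t$. There are fewer than $Q$ such vectors, so some value
remains.

\subparagraph*{The boxes.}
For $\tau\in\mathcal T$ and $a\in\Z_p$ let
$f_\tau(a)=\|\vec a\|^2-2\ip{\tau}{\vec a}$. Since $|\tau_t|\le B+1$, this is an
integer of absolute value at most $2mB^2$. Expanding the square gives
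\begin{equation}\label{eq:square}
\|\vec x+\vec y+\vec z-\tau\|^2
=\underbrace{f_\tau(x)+f_\tau(y)+f_\tau(z)+\|\tau\|^2}_{F_\tau}
+\underbrace{2\big(\ip{\vec x}{\vec y}+\ip{\vec x}{\vec z}+\ip{\vec y}{\vec z}\big)}_{I}.
\end{equation}
We say that $(x,y,z)$ \emph{passes} $\tau$ if
\[ F_\tau\le6m\qquad\text{and}\qquad h(\vec x)+h(\vec y)+h(\vec z)=h(\tau). \]
This depends only on the three labels $(f_\tau(a),h(\vec a))$ for $a=x,y,z$. For
every $\tau$ and every triple of labels that satisfies both conditions, we add
to $\mathcal B$ the box of all $(x,y,z)$ with these labels. For a fixed $\tau$
these boxes are disjoint, so $N(x,y,z)$ is the number of $\tau\in\mathcal T$ that
$(x,y,z)$ passes. The third hash value is determined by the other two, and hence
\[
|\mathcal B|\le3^m\,(4mB^2+1)^3\,Q^2\le4\cdot1200^m\,(4mB^2+1)^3\le2^{11m}
\]
for large enough $m$.

\subparagraph*{Correctness.}
Suppose that no two of $x,y,z$ are aligned, so that $|I|\le6m$. Fix
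$\tau\in\mathcal T$ and let $d=\vec x+\vec y+\vec z-\tau$. If $d=0$, then
$F_\tau=-I\le6m$ by~\eqref{eq:square}, and $h(d)=0$. So the triple passes
$\tau$. Conversely, if the triple passes $\tau$, then
$\|d\|^2=F_\tau+I\le12m$ and $h(d)=0$. So $d=0$ by~\eqref{eq:hash}. It follows
that $N(x,y,z)=[\vec x+\vec y+\vec z\in\mathcal T]$, and \eqref{eq:carry}
completes the argument.

\subparagraph*{Running time.}
We enumerate $\mathcal S$ by extending prefixes of squared length at most $12m$.
Each such prefix extends with zeros to a member of $\mathcal S$, so finding $h$
takes time $20^mm^{\bigo(1)}$. There are at most $2^{11m}\le p$ boxes. Testing
every triple in $\Z_p^3$ against every box takes time $p^4m^{\bigo(1)}$.
\end{proof}

For $x,y,z\in\Z_p^k$ we define
\[ N_k(x,y,z)=\prod_{b=0}^{k-1}N(x^b,y^b,z^b). \]
This function has two useful descriptions. First, it can be evaluated with $k$
table lookups. Second, it is the number of boxes containing $(x,y,z)$ in the
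list $\mathcal B^k$, which has one box
$\prod_bX_b\times\prod_bY_b\times\prod_bZ_b$ for each $k$-tuple of boxes
$X_b\times Y_b\times Z_b$ from $\mathcal B$. We chose $B$ so that
\[ |\mathcal B^k|\le2^{11km}\le B^m=p, \]
although the group has $p^k$ elements.

\begin{lemma}\label{lem:count}
Consider $\bigo(n)$ online queries, each consisting of $x$, $z$, a vector
$w\in\{0,1\}^n$, and a shift. With an $\bigo(n^{3-\eps})$-time oracle for
Counting OMv, one can compute for each query the numbers
\[ S_i=\sum_jw_j\,N_k(\hat x_i,\hat y_{ij},\hat z_j),\qquad i=1,\dots,n, \]
in total time $\bigo(n^{3-\eps/2})$. With an oracle for Mod-$q$ OMv, one can
compute them modulo $q$ in the same time.
\end{lemma}

\begin{proof}
For every shift $(r,s)$ and every box $X\times Y\times Z$ in $\mathcal B^k$, we
start one instance of the oracle on the matrix $A^{r,s,Y}$ with entries
$[\hat y_{ij}\in Y]$. This matrix does not depend on any query. Given a query
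with shift $(r,s)$, we form for each box the vector $w^Z$ with entries
$w_j[\hat z_j\in Z]$, and we send it to the corresponding instance. By the second
description of $N_k$,
\[
S_i=\sum_{X\times Y\times Z\in\mathcal B^k}[\hat x_i\in X]\cdot
\big(A^{r,s,Y}w^Z\big)_i .
\]
The same identity holds modulo $q$.

\subparagraph*{Running time.}
There are at most $p^3\le n^{3\eps/8}$ instances, and each receives $\bigo(n)$
vectors. Together they take time $\bigo(n^{3-5\eps/8})$, times $\bigo(\log n)$ if
the oracle is randomized. Writing down their matrices takes time
$\bigo(p^3n^2)$. The remaining work is $\bigo(pn)$ per query, plus the tables of
Lemma~\ref{lem:boxes}.
\end{proof}

\section{Stage 3: Correcting the exceptional entries}\label{sec:correct}

We can now combine the stages. It also remains to translate the integer equation
of Exact OMv into equations over $\Z_p^k$.

\begin{proof}[Proof of Theorem~\ref{thm:exact}]
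Let $\beta=(p-1)/2$. We have $\beta\ge n^{\eps/9}$, so $\beta^k>n^c$. Hence every
input number $a$ has $k$ digits $a^0,\dots,a^{k-1}\in\{0,\dots,\beta-1\}$ in base
$\beta$. A \emph{carry vector} is a vector $\kappa\in\{0,1\}^{k+1}$ with
$\kappa_0=\kappa_k=0$. The equation $M_{ij}+v_j=u_i$ holds if and only if some
carry vector satisfies
\begin{equation}\label{eq:blocks}
(\kappa_b-\beta\kappa_{b+1}-u_i^b)+M_{ij}^b+v_j^b=0
\qquad\text{for all }0\le b<k .
\end{equation}
At most one carry vector does so, because \eqref{eq:blocks} determines
$\kappa_{b+1}$ from $\kappa_b$. The left-hand side of~\eqref{eq:blocks} has
absolute value less than $2\beta<p$. So it is zero if and only if it is zero
modulo $p$.

We define $y_{ij}^b=M_{ij}^b$ in $\Z_p$, and we preprocess $y$ as in
Lemmas~\ref{lem:shift} and~\ref{lem:count}. In each round and for each carry
vector $\kappa$, we run Algorithm~\ref{alg:main} with the given $w$ and with
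\[ x_i^b=\kappa_b-\beta\kappa_{b+1}-u_i^b,\qquad z_j^b=v_j^b . \]
We output the sum of the $2^{k-1}$ resulting vectors.

\subparagraph*{Correctness.}
By the above, it suffices to show that Algorithm~\ref{alg:main} returns
$\sum_jw_j[x_i+y_{ij}+z_j=0]$ in row $i$. Consider the contribution of one column
$j$. If $(i,j)$ is not exceptional, then Lemma~\ref{lem:boxes} applies to every
block, and Stage~2 contributes
\[
w_j\,N_k(\hat x_i,\hat y_{ij},\hat z_j)
=w_j\prod_b[\hat x_i^b+\hat y_{ij}^b+\hat z_j^b=0]
=w_j\,[x_i+y_{ij}+z_j=0].
\]
If $(i,j)$ is exceptional, then it appears exactly once in $E$. Stage~3 then
subtracts what Stage~2 contributed and adds the correct value. With a Mod-$q$
oracle we perform these additions modulo~$q$.

\subparagraph*{Running time.}
We run Algorithm~\ref{alg:main} $\bigo(n)$ times. Stage~1 takes time
$\bigo(n^{2-\delta})$ per run by Lemma~\ref{lem:shift}. Stage~3 spends constant
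time on each of $\bigo(n^{2-\delta})$ entries, since $N_k$ is evaluated by table
lookups. Stage~2 takes time $\bigo(n^{3-\eps/2})$ in total by
Lemma~\ref{lem:count}, and $\delta<\eps/2$.
\end{proof}

The reduction does not amortize. Each round makes $\bigo(p)$ oracle queries and
spends $\bigo(n^{2-\delta})$ further time. So an oracle with polynomial
preprocessing time and worst-case query time $\bigo(n^{2-\eps})$ gives a data
structure for Exact OMv with polynomial preprocessing time and worst-case query
time $\bigo(n^{2-\delta})$.

\section{From equations to minima}\label{sec:minima}

We find the minima one bit at a time, starting from the most significant one.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Add $n^c$ to all finite entries of the matrix and the vectors, and replace
$\infty$ with $5n^c$. Sums of two originally finite entries are now at most
$4n^c$, and all other sums are at least $5n^c$. So the original product can be
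read off the new one.

Choose $\ell=\bigo(\log n)$ with $2^\ell>5n^c$. For $0\le t\le\ell$ let
$M^{(t)}=\lfloor M/2^t\rfloor$ and $v^{(t)}=\lfloor v/2^t\rfloor$ entrywise, and
let $\mu^{(t)}=M^{(t)}\star v^{(t)}$. Then $\mu^{(\ell)}=0$, and we want
$\mu^{(0)}$. For all $i$ and $j$, the sum $M^{(t)}_{ij}+v^{(t)}_j$ exceeds
$2(M^{(t+1)}_{ij}+v^{(t+1)}_j)$ by $0$, $1$, or $2$. Consequently,
\[ \mu^{(t)}_i\in2\mu^{(t+1)}_i+\{0,1,2\}. \]
We keep an Exact OMv instance for each matrix $M^{(t)}$. Once $\mu^{(t+1)}$ is
known, we query it with $v^{(t)}$ and the all-ones vector $w$, first for the
targets $u_i=2\mu^{(t+1)}_i$ and then for the targets $u_i=2\mu^{(t+1)}_i+1$. In
each row, $\mu^{(t)}_i$ is the first target with a nonzero count, or
$2\mu_i^{(t+1)}+2$ if both counts are zero. All numbers are at most $n^{c+1}$, so
Theorem~\ref{thm:exact} proves the first claim.

For the second claim we only get counts modulo $q$. We repeat each query
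$\bigo(\log n)$ times with independent uniform vectors $w\in\{0,1\}^n$. If a row
has no solution, all its answers are zero. If it has a solution $j$, then
flipping $w_j$ changes the answer by one, so each answer is nonzero modulo $q$
with probability at least $1/2$. By a union bound, all rows are decided correctly
in all rounds with high probability.

The overhead is $\bigo(\log^2n)$, which we absorb by halving $\delta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:equiv}]
Each of Problems 2--5 solves Counting OMv. Given $A$ and $w$, put
$M_{ij}=1-A_{ij}$ and $v_j=1-w_j$. Then $(Aw)_i$ is the number of indices $j$
with $M_{ij}+v_j=0$. Problems 2, 3, and 5 give this number directly. Problem 4
gives it by a binary search over the rank, run in all rows at once.

Conversely, suppose that Counting OMv is truly subcubic. By
Theorem~\ref{thm:exact}, so is Exact OMv, for every constant $c$. To solve
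Problem 5, we compute $M\star v$ by Theorem~\ref{thm:main} and use it as the
target of an Exact OMv query. Problem 4 reduces to Problem 3, with $c+1$ in place
of $c$, by a binary search over $u_i$ in all rows at once.

It remains to solve Problem 3. Let all numbers be less than $2^\ell$, where
$\ell=\bigo(\log n)$. Fix $i$ and $j$, and let
\[ g_t=\lfloor u_i/2^t\rfloor-\lfloor M_{ij}/2^t\rfloor-\lfloor v_j/2^t\rfloor . \]
We have $g_\ell=0$, and we want to know whether $g_0\ge1$. Moreover,
$g_t=2g_{t+1}+e_t$, where $e_t\in\{-2,\dots,1\}$ is bit $t$ of $u_i$ minus bits
$t$ of $M_{ij}$ and $v_j$. If $g_{t+1}\ge2$, then $g_t\ge2$. If $g_{t+1}\le0$,
then $g_t\le1$. If $g_{t+1}=1$, then $g_t\ge2$ exactly when $e_t\ge0$. Hence
$g_0\ge2$ if and only if some $t$ has $g_{t+1}=1$ and $e_t\ge0$, and there is at
most one such $t$. This shows that
\[
[M_{ij}+v_j<u_i]=[g_0=1]+\sum_{t=0}^{\ell-1}[g_{t+1}=1]\cdot[e_t\ge0].
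\]
Split each term of the sum according to the three bits that determine $e_t$. The
sum over $j$ of each resulting term is the answer to one Exact OMv query. We
exclude matrix entries with the wrong bit by replacing them with $2^\ell$, and
columns with the wrong bit by setting $w_j=0$. We ignore rows with the wrong bit
or with a negative target. In total we use $\bigo(\log n)$ fixed matrices and
$\bigo(\log n)$ queries per round.
\end{proof}

\section{Handling large weights}\label{sec:large}

The savings in Theorem~\ref{thm:main} depend on the size of the weights. With
randomization this dependence disappears.

\begin{corollary}\label{cor:large}
If Mod-$q$ OMv can be solved in time $\bigo(n^{3-\eps})$, then for every $W\ge2$,
Min-Plus OMv with entries in $\{-W,\dots,W\}\cup\{\infty\}$ can be solved in time
$n^{3-\delta}\log^{\bigo(1)}(nW)$ with high probability, where
$\delta=2^{-\bigo(1/\eps)}$.
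\end{corollary}

\begin{proof}
If $\log W>n$, the obvious algorithm is fast enough. Otherwise we follow the
proof of Theorem~\ref{thm:main} with $\ell=\bigo(\log W)$ scales. A correct
execution tests $\bigo(n^3\ell)$ equations $M^{(t)}_{ij}+v^{(t)}_j=u_i$, and these
do not depend on our random choices. In each equation that fails, the difference
of the two sides has $\bigo(\ell)$ prime factors. This gives $\bigo(n^5)$ primes
in total. A random prime $P\in[n^8,2n^8]$ is none of them with high probability,
and then we may test all equations modulo $P$.

Residues $a,a',a''\in\{0,\dots,P-1\}$ satisfy $a+a'\equiv a''\pmod P$ if and only
if $a+a'\in\{a'',a''+P\}$. So each query becomes two Exact OMv queries with
entries at most $n^9$, and we apply Theorem~\ref{thm:exact} with $c=9$.
\end{proof}

\section{Shortest paths under vertex arrivals}\label{sec:arrivals}

We close with an online shortest path problem. Vertices $1,\dots,n$ of a directed
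graph arrive one at a time, each with its edges to and from earlier vertices. The
weights are integers of absolute value at most $n^c$, and there are no negative
cycles. After each arrival we have to report all distances to and from the new
vertex in the current graph. Updating the distance matrix takes time
$\Theta(n^2)$ per arrival, and the matrix can change completely each time.

\begin{corollary}
If Mod-$q$ OMv is truly subcubic for some fixed $q\ge2$, then all $n$ arrivals
can be processed in truly subcubic total time, with high probability.
\end{corollary}

\begin{proof}
Let $d_t$ denote distances in the graph on the first $t$ vertices. Instead of
$d_t$ we store the answers reported so far. That is, we let $U_{ah}=d_h(a,h)$ for
$a\le h$ and $L_{hb}=d_h(h,b)$ for $b\le h$, and all other entries are $\infty$.
Column $h$ of $U$ and row $h$ of $L$ are written when $h$ arrives, and they never
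change. For $a,b\le t$ we have
\[ d_t(a,b)=\min_{h\le t}\,(U_{ah}+L_{hb}). \]
Indeed, each finite term is the length of a walk from $a$ to $b$, and a shortest
path can be split at its latest vertex $h$.

Let $v$ be the vector of weights of the edges into vertex $t+1$. Some shortest
path to $t+1$ visits it only at the end, so the distances to it are
$U\star(L\star v)$. The distances from it are obtained in the same way from the
transposed matrices. Each arrival thus needs four min-plus products.

Let $s=\lceil\sqrt n\rceil$, and cut $U$ and $L$ into $s\times s$ submatrices. A
submatrix of $U$ is final once all vertices that index its columns have arrived.
The same holds for $L$ and its rows. We give each final submatrix, and its
transpose, to the algorithm of Theorem~\ref{thm:main}. All numbers are
polynomial in $s$, so this algorithm handles $s$ vectors in time
$\bigo(s^{3-\delta})$ for a constant $\delta>0$. There are $\bigo((n/s)^2)$
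submatrices, and each receives $\bigo(n)$ vectors. They take time
$\bigo((n/s)^3s^{3-\delta})=\bigo(n^{3-\delta/2})$ in total. The at most $s$
columns of $U$ and rows of $L$ outside final submatrices are handled directly,
in time $\bigo(ns)$ per product. Combining the partial results takes time
$\bigo(n^2/s)$ per product. These two steps add $\bigo(n^{2.5})$ overall.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AASW26}
A.~Abboud, S.~Akmal, R.~Safier, and N.~Wallheimer.
Lower bounds for structured OMv, APSP, and triangle detection.
arXiv:2611.39095, 2026.

\bibitem{AV26}
J.~Alman and V.~Vassilevska Williams.
Truly subquadratic 3SUM and truly subcubic APSP via triangles in sparse lopsided
graphs. arXiv:2610.06783, 2026.

\bibitem{AW17}
J.~Alman and R.~Williams.
Probabilistic rank and matrix rigidity. In \emph{STOC}, 2017.

\bibitem{AGM97}
N.~Alon, Z.~Galil, and O.~Margalit.
On the exponent of the all pairs shortest path problem.
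\emph{J. Comput. Syst. Sci.}, 54(2), 1997.

\bibitem{AMS12}
N.~Alon, A.~Moitra, and B.~Sudakov.
Nearly complete graphs decomposable into large induced matchings and their
applications. In \emph{STOC}, 2012.

\bibitem{Beh46}
F.~A. Behrend.
On sets of integers which contain no three terms in arithmetical progression.
\emph{Proc. Natl. Acad. Sci. USA}, 32(12), 1946.

\bibitem{CKL18}
D.~Chakraborty, L.~Kamma, and K.~G. Larsen.
Tight cell probe bounds for succinct Boolean matrix-vector multiplication.
In \emph{STOC}, 2018.

\bibitem{CIMY26}
T.~M. Chan, R.~Itakura, Z.~Ma, and Y.~Yu.
3SUM made simpler (without matrix multiplication), $k$-SUM hypothesis refuted for
odd $k$, and real 3SUM/APSP derandomized. arXiv:2610.42012, 2026.

\bibitem{CDXZ22}
S.~Chi, R.~Duan, T.~Xie, and T.~Zhang.
Faster min-plus product for monotone instances. In \emph{STOC}, 2022.

\bibitem{FPS26}
N.~Fischer, A.~Polak, and J.~Schmidt.
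Real-to-integer reduction for all-pairs shortest paths. arXiv:2611.04847, 2026.

\bibitem{HKNS15}
M.~Henzinger, S.~Krinninger, D.~Nanongkai, and T.~Saranurak.
Unifying and strengthening hardness for dynamic problems via the online
matrix-vector multiplication conjecture. In \emph{STOC}, 2015.

\bibitem{Hoe63}
W.~Hoeffding.
Probability inequalities for sums of bounded random variables.
\emph{J. Amer. Statist. Assoc.}, 58(301), 1963.

\bibitem{HP25}
B.~Hu and A.~Polak.
Non-Boolean OMv: One more reason to believe lower bounds for dynamic problems.
In \emph{ESA}, 2025.

\bibitem{LW17}
K.~G. Larsen and R.~Williams.
Faster online matrix-vector multiplication. In \emph{SODA}, 2017.

\bibitem{Str69}
V.~Strassen.
Gaussian elimination is not optimal. \emph{Numer. Math.}, 13, 1969.

\bibitem{VW13}
V.~Vassilevska Williams and R.~Williams.
Finding, minimizing, and counting weighted subgraphs.
\emph{SIAM J. Comput.}, 42(3), 2013.

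\bibitem{VW18}
V.~Vassilevska Williams and R.~Williams.
Subcubic equivalences between path, matrix, and triangle problems.
\emph{J. ACM}, 65(5), 2018.

\end{thebibliography}

\end{document}
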